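\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\DeclareMathOperator{\lt}{\sf L}
\DeclareMathOperator{\Hom}{\sf Hom}
\DeclareMathOperator{\id}{\sf id}
\newcommand{\F}{\mathbb{F}}
\newcommand{\vep}{\varepsilon}
\newcommand{\ov}{\overline}
\renewcommand{\phi}{\varphi}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}

\begin{document}

\title[Images and duals of linear lattices]{On homomorphic images and duals of lattices of permuting equivalence relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A lattice is linear if it is isomorphic to a lattice of pairwise permuting equivalence relations. We construct a finite linear lattice with a homomorphic image which is not linear. Thus, linear lattices do not form a variety; this answers a question going back to J\'onsson's work of 1953. The dual of the same lattice is not linear, either, so that the class of linear lattices is not self-dual.

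The construction associates finite modular lattices with simplicial complexes. It also shows that there is no algorithm deciding whether a given finite modular lattice is linear.
\end{abstract}

\maketitle

\section{Introduction}
A lattice is \emph{linear}, or has a \emph{representation of type} $1$, if it embeds into the lattice of equivalence relations on some set in such a way that any two relations in the image permute. Examples are the lattices of subspaces, of submodules, and of normal subgroups, and the congruence lattices of algebras with a Mal'cev term.

J\'onsson showed that linear lattices satisfy the Arguesian identity \cite{j53}, that the converse holds for complemented lattices \cite{j54}, and that the class of linear lattices can be defined by quasi-identities \cite{j59}. This left the question whether it can be defined by identities, that is, whether it is closed under homomorphic images. Haiman developed a proof theory for linear lattices \cite{h85} and showed that no finite set of identities will do \cite{h91}. To our knowledge, J\'onsson's question has remained open, and so has the question whether the dual of a linear lattice is linear; for background see \cite{h85,fmr,kry}. We answer both.

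\begin{theorem}\label{main}
There is a finite linear lattice $L$ such that
\begin{enumerate}
\item some homomorphic image of $L$ is not linear, and
\item the dual of $L$ is not linear.
\end{enumerate}
In particular, the class of linear lattices is neither a variety nor self-dual.
\end{theorem}

Our starting point was Herrmann's study \cite{herr} of equational decision problems for modular lattices of finite height. There, following Freese \cite{freese}, relations are forced upon a frame by retractive terms, and implications are thereby turned into identities. Theorem~\ref{main} shows that, for linear lattices, some implications cannot be replaced by any set of identities.

The decision problems of \cite{herr} concern a fixed lattice or class and have formulas as input. So do the classical results: word problems for finitely presented lattices are unsolvable in any variety containing the subspace lattice of an infinite dimensional vector space \cite{hut,lip}, while the identities of subspace lattices of given characteristic are decidable \cite{hh,hc}. Our second result has the lattice as input.

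\begin{theorem}\label{undec}
There is no algorithm which decides, for any given finite modular lattice, whether it is linear.
\end{theorem}

In Section~\ref{lat} we associate with a simplicial complex $K$, containing a closed $3$-manifold, a finite modular lattice $L_K$ and a homomorphic image $\ov L_K$. The latter consists of projective geometries over the $2$-element field, glued according to $K$, with a twist at one triangle. A representation has to exhibit the twist as a coboundary with coefficients in a local system on $K$. For $\ov L_K$ the local system is forced to be constant on the manifold, and the fundamental class is an obstruction (Section~\ref{obs}). The lattice $L_K$ has one more layer. This leaves room for a non-constant local system, and the obstruction may disappear in the universal cover (Section~\ref{rep}). The theorems are derived in Section~\ref{concl}.

Twisted gluings of projective geometries have been used by Freese \cite{freese} and Haiman \cite{h91}. For incidence theorems arising from closed surfaces see Fomin and Pylyavskyy \cite{fp}. That a linear system may be inconsistent and yet have a non-commutative solution is the principle behind the solution groups of Cleve, Liu, and Slofstra \cite{cls}, which Fritz \cite{fritz} applied to quantum logic. The branched covering in Subsection~\ref{coset} is modelled on work of Bestvina and Brady \cite{bb} and Leary \cite{leary}. Apart from standard topology, we use only Gromov's criterion for cube complexes and, for Theorem~\ref{undec}, the Novikov--Boone Theorem.

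\section{Preliminaries}

\subsection{Representations}
We consider finite lattices and write $a+b$ for joins and $a\cap b$ for meets. A \emph{representation} of $L$ on a set $X\neq\emptyset$ is a lattice homomorphism $\rho$ into the lattice of equivalence relations on $X$ such that $\rho(a+b)=\rho(a)\circ\rho(b)$ for all $a,b$. Thus, $L$ is linear if and only if it has an injective representation. The classes of $\rho(a)$ are the $a$-\emph{blocks}. We call $\rho$ \emph{normalized} if $\rho(0)$ is equality and $\rho(1)=X^2$.

Given an interval $[a,b]$ and $x\in X$, one has an induced normalized representation of $[a,b]$ \emph{at} $x$, namely on the set of $a$-blocks within the $b$-block of $x$. In particular, if $L$ is linear and $c<d$ in $L$, then $L$ has a normalized representation with $\rho(c)\neq\rho(d)$.

\subsection{Coordinates}\label{coord}
All vector spaces are over the $2$-element field $\F$. For a finite vector space $E$, we denote by $E^*$ the dual space and by $\lt(E)$ the lattice of subspaces. Observe that $E$ is determined by $\lt(E)$: the non-zero vectors are the atoms, and the sum of two distinct ones is the third atom below their join.

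Let $A$ be any vector space and $Y$ an affine space over $A\otimes E$. The \emph{standard} representation of $\lt(E)$ on $Y$ has $(x,y)\in\rho(U)$ if and only if $y-x\in A\otimes U$. The following is a case of classical coordinatization, cf.\ \cite{j54}. We include a proof.

\begin{lemma}\label{co}
\begin{enumerate}
\item If $\dim E\geq3$, then any normalized representation of $\lt(E)$ is standard, for suitable $A$ and affine structure.
\item If $\dim E\geq2$, then any isomorphism between standard representations of $\lt(E)$, over $A$ and $A'$, is an affine map with linear part $g\otimes\id_E$, where $g:A\to A'$ is an isomorphism.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a basis $b_1,\ldots,b_n$ of $E$. Let $H_i$ be the kernel of the $i$-th coordinate and $H_{ij}$ the kernel of the sum of the $i$-th and $j$-th coordinates, $i\neq j$.

(i) By permutability, the underlying set $Y$ is the product of the $Y/\rho(H_i)$. Fix a block $A$ of $\rho(\F(b_1+\cdots+b_n))$. It maps bijectively onto each factor. Thus, we may assume that $Y=A^n$ and that this block is the diagonal. Since $H_{ij}\supseteq H_i\cap H_j$, the relation $\rho(H_{ij})$ is given by an equivalence relation $\approx_{ij}$ on the pairs of $i$-th and $j$-th coordinates. As $H_{ij}$ is a complement of both $H_i$ and $H_j$ in $[H_i\cap H_j,E]$, each class of $\approx_{ij}$ is the graph of a permutation of $A$. One of these is the identity.

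For distinct $i,j,k$ one has $H_{ij}\cap H_{jk}\subseteq H_{ik}$, whence
\[ (a,b)\approx_{ij}(a',b'),\ (b,c)\approx_{jk}(b',c')\ \Longrightarrow\ (a,c)\approx_{ik}(a',c'). \]
The cases $(b,b')=(c,c')$ and $(a,a')=(b,b')$ show that $\approx_{ij}$, $\approx_{ik}$, and $\approx_{jk}$ coincide. So all $\approx_{ij}$ are the same relation $\approx$. Its classes are closed under composition and inversion; they form a group acting regularly on $A$. Identifying $A$ with this group, we have $(a,b)\approx(a',b')$ if and only if $ba^{-1}=b'a'^{-1}$.

It follows that moving within a block of $\F(b_i+b_j)$ means multiplying the $i$-th and $j$-th coordinates on the right by a common element. Since $b_1+b_3=(b_1+b_2)+(b_2+b_3)$, each triple $(g,1,g)$ is of the form $(h,hh',h')$. Hence $g^2=1$, and $A$ is a vector space over $\F$. Now $\rho$ agrees with the standard representation on the $H_i$ and $H_{ij}$. These generate $\lt(E)$, since each atom is a meet of some of them.

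(ii) Choosing origins, we may assume that the isomorphism maps $A^n$ onto $A'^n$ and $0$ to $0$. Due to the $H_i$, it acts coordinatewise, by bijections $g_i$. Due to $H_{ij}$, the value $g_i(a)+g_j(b)$ depends only on $a+b$. Thus, all $g_i$ are equal and additive.
\end{proof}

Consider a representation of any lattice on $X$, an interval $I\cong\lt(E)$ with $\dim E\geq3$, and $x\in X$. By (i), the induced representation of $I$ at $x$ is standard over some $A$, the \emph{group of $I$ at $x$}. That of any subinterval is then standard over the same $A$. Thus, if two such intervals share a subinterval $J$ of height at least $2$, then by (ii) there is a unique isomorphism between their groups at $x$ for which the two affine structures belonging to $J$ agree. We speak of \emph{identification via} $J$. It is also the identification via any subinterval of $J$ of height at least $2$.

\subsection{Complexes}
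Chains, cochains, and (co)homology of simplicial complexes are with coefficients in $\F$. A complex is \emph{flag} if any finite set of pairwise adjacent vertices is a simplex. Barycentric subdivisions are flag, and so are coverings of flag complexes.

A \emph{local system} on a complex $K$ consists of groups $A_p$ for the vertices $p$ and isomorphisms $g_{pp'}=g_{p'p}^{-1}:A_p\to A_{p'}$ for the edges, such that $g_{p'p''}g_{pp'}=g_{pp''}$ for each triangle. It is \emph{constant} on a connected subcomplex $M$ if the $A_p$, $p\in M$, can be identified so that $g_{pp'}=\id$ for all edges of $M$. This is always so if $\pi_1(M)\to\pi_1(K)$ is trivial.

\section{Lattices associated with a complex}\label{lat}

\subsection{The data}\label{data}
Fix a finite connected $3$-dimensional flag complex $K$ with vertex set $P$, and a subcomplex $M$ which is a closed connected $3$-manifold. Also, fix a tetrahedron $\sigma_0$ of $M$ and a triangle $t_0\subseteq\sigma_0$.

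Let $V=\F^P$, with basis $P$. For a simplex $\sigma$, let $V_\sigma$ consist of the sums of an even number of vertices of $\sigma$. Thus, for an edge $e=\{p,p'\}$ one has $V_e=\{0,u_e\}$ where $u_e=p+p'$. Observe that $V_\sigma\cap V_{\sigma'}=V_{\sigma\cap\sigma'}$, with $V_\emptyset=0$.

Let $Q$ consist of three copies of each maximal simplex of $K$, and write $|q|$ for the simplex of which $q$ is a copy. Let $\Omega$ be the vector space of all subsets of $Q$ of even size. For a simplex $\sigma$ and a subspace $N$ of $\Omega$ put
\begin{align*}
N_\sigma&=\{\omega\in\Omega\mid \sigma\subseteq|q|\text{ for all }q\in\omega\},\\
V(N)&=\{u\in V\mid u\in V_{|q|}\text{ for all }q\in\omega\in N\}.
\end{align*}
Then $\dim N_\sigma\geq2$, $V_\sigma\subseteq V(N_\sigma)$, $V(0)=V$, and $V(N+N')=V(N)\cap V(N')$.

The twist is given by the following two functions. Let $\vep\in\Omega^*$ be the parity of the number of copies of $\sigma_0$ in $\omega$. For $u,u'\in V$, put $k(u,u')=1$ if $u,u'$ are distinct non-zero elements of $V_{t_0}$, and $k(u,u')=0$ otherwise.

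\begin{fact}\label{ext}
\begin{enumerate}
\item For each proper face $t$ of $\sigma_0$ there is $\chi:V_t\to\F$ such that $k(u,u')=\chi(u)+\chi(u')+\chi(u+u')$ on $V_t$.
\item For each subspace $N$ of $\Omega$, the set $E(N)=V(N)\times N^*$ is a vector space under
\[ (u,f)+(u',f')=(u+u',\,f+f'+k(u,u')\vep|_N). \]
\end{enumerate}
\end{fact}
\begin{proof}
(i) For $t=t_0$, let $\chi$ be the characteristic function of one non-zero vector. Otherwise $\dim V_t\cap V_{t_0}\leq1$, so that $\chi=0$ will do.

(ii) Assume $\vep|_N\neq0$. Some $\omega\in N$ then contains a copy of $\sigma_0$ and, being even, a copy of another maximal simplex. So $V(N)\subseteq V_t$ for a proper face $t$ of $\sigma_0$, and $(u,f)\mapsto(u,f+\chi(u)\vep|_N)$ is an isomorphism onto the direct sum.
\end{proof}

\subsection{The lattices}
Let $\ov L_K$ consist of all triples $(U,N,h)$ where $N$ is a subspace of $\Omega$, $U$ is a subspace of $V(N)$, and $h:U\to N^*$ is a map whose graph is a subspace of $E(N)$. Writing $h(u,\omega)$ for $h(u)(\omega)$, this means
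\begin{equation}\label{tw}
h(u+u',\omega)=h(u,\omega)+h(u',\omega)+k(u,u')\vep(\omega).
\end{equation}
Put $(U,N,h)\leq(U',N',h')$ if $U\subseteq U'$, $N\supseteq N'$, and $h=h'$ on $U\times N'$.

Let $L_K$ consist of all $(U,N,h,B)$ where $(U,N,h)\in\ov L_K$ and $B$ is a subspace of $\Omega$ with $N\subseteq B$ and $U\subseteq V(B)$. For the order we require, in addition, $B\supseteq B'$.

\begin{fact}\label{ops}
$L_K$ and $\ov L_K$ are finite modular lattices, and omitting $B$ is a homomorphism of $L_K$ onto $\ov L_K$. More precisely, given $a=(U,N,h,B)$ and $a'=(U',N',h',B')$, the map $d=h+h'$ is bilinear on $(U\cap U')\times(N\cap N')$. If $U_0$ and $N_0$ denote its left and right kernel, then
\begin{align*}
a\cap a'&=(U_0,\,N+N',\,h_\cap,\,B+B'),\\
a+a'&=(U+U',\,N_0,\,h_+,\,B\cap B'),
\end{align*}
where $h_\cap$ and $h_+$ are the unique maps satisfying \eqref{tw} which agree with $h$ and $h'$ wherever these are defined.
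\end{fact}
\begin{proof}
Bilinearity holds since the last terms in \eqref{tw} cancel. For $u\in U_0$, the forms $h(u)$ and $h'(u)$ have a unique common extension to $N+N'$; this gives $h_\cap$. Restricted to $N_0$, the graphs of $h$ and $h'$ are subspaces of $E(N_0)$ which agree over $U\cap U'$. Their sum is the graph of $h_+$.

Any lower bound of $a,a'$ has its first component within $U_0$, and any upper bound has its second component within $N_0$. It follows that the displayed elements are the meet and the join. The first three components do not depend on $B,B'$, and the same formulas apply in $\ov L_K$.

Finally, $r(a)=\dim U-\dim N-\dim B$ is strictly increasing. It satisfies $r(a)+r(a')=r(a\cap a')+r(a+a')$, since $U_0$ and $N_0$ have the same codimension in $U\cap U'$ and $N\cap N'$. This proves modularity.
\end{proof}

\subsection{Some elements and intervals}\label{elem}
In $L_K$ we write $(U,N,h)$ for $(U,N,h,N)$. The following then applies to both lattices. Put
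\[ \phi_N=(0,N,0),\quad \phi=\phi_0,\quad \psi_\sigma=(V_\sigma,0,0),\quad \beta_e=(V_e,N_e,0), \]
where $e$ is an edge. The interval $[\phi,1]$ consists of the $(U,0,0)$ and is isomorphic to $\lt(V)$. The $\phi_N$ form a sublattice with bounds $0,\phi$, isomorphic to $\lt(\Omega^*)$ via annihilators. In $\ov L_K$ this is all of $[0,\phi]$.

\begin{fact}\label{calc}
\begin{enumerate}
\item $\beta_e+\phi=\psi_e$, and $(\beta_e+\phi_N)\cap\phi=\phi_N$ for $N\subseteq N_e$.
\item Let $t$ be a triangle and $N\subseteq N_t$. If $t\neq t_0$ or $\vep|_N=0$, then $(\phi_N+\sum_{e\subseteq t}\beta_e)\cap\phi=\phi_N$.
\item If $e_0,e_1,e_2$ are the edges of $t_0$, then $\phi_{N_{t_0}}\leq\beta_{e_1}+\beta_{e_2}$ and $\beta_{e_0}\cap(\beta_{e_1}+\beta_{e_2})\leq\phi$.
\end{enumerate}
\end{fact}
\begin{proof}
(i) is immediate from Fact~\ref{ops}. In (ii), $(V_t,N,0)$ satisfies \eqref{tw} and is an upper bound of the summands. In (iii), one has $\beta_{e_1}+\beta_{e_2}=(V_{t_0},N_{t_0},h)$ with $h(u_{e_0})=\vep|_{N_{t_0}}$. This form is not $0$, since $t_0$ lies in a second tetrahedron of $M$.
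\end{proof}

For a simplex $\sigma$ and $N\subseteq N_\sigma$, let $E(\sigma,N)$ be the subspace $V_\sigma\times N^*$ of $E(N)$, and let $R(\sigma,N)$ be the interval $[\phi_N,\psi_\sigma]$ of $\ov L_K$. Then $R(\sigma,N)\cong\lt(E(\sigma,N))$ via
\[ (U,N',h)\mapsto\{(u,f)\mid u\in U,\ f|_{N'}=h(u)\}. \]
Here, $\phi$ corresponds to $0\times N^*$.

\section{Representing $L_K$}\label{rep}

\begin{theorem}\label{pos}
If the universal cover $\tilde K$ of $K$ has $H_3(\tilde K)=0$, then $L_K$ is linear.
\end{theorem}

\subsection{Outline}
We pass from $K$ to a translation invariant complex $\Sigma$ with vertex set $V$. The twist defines a $3$-cocycle on $\Sigma$ which becomes a coboundary on a covering of $\Sigma$ (Subsections~\ref{coset} and \ref{coch}). The points of the representation will be pairs consisting of a vertex $v$ and a linear map from $\Omega$ into the space of functions on the fibre over $v$ (Subsection~\ref{model}). The component $B$ controls these functions up to constants, the components $N$ and $h$ control the constants.

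\subsection{The coset complex}\label{coset}
Let $\Sigma$ be the complex with vertex set $V$ whose simplices are the non-empty subsets of the cosets $v+V_\sigma$, $\sigma$ a simplex of $K$. Since $K$ is connected, $\Sigma$ has two components, given by the vectors of odd and of even weight. They are isomorphic via a translation.

We use the following, see \cite[I.7.19, II.4.1, II.5.20]{bh}: a simply connected finite dimensional cube complex, in which all vertex links are flag, is a complete CAT(0) space. Such a space is contractible, and the nearest point projection onto a closed ball is continuous.

\begin{lemma}\label{cover}
If $H_3(\tilde K)=0$, then the universal cover of each component of $\Sigma$ has $H^3=0$.
\end{lemma}
\begin{proof}
Consider the odd component $\Sigma_1$, and view $V$ as the vertex set of the cube $[0,1]^P$. Let $C$ be the union of those faces whose set of free coordinates is a simplex of $K$. In $C$, each vertex has link $K$. Obtain $C^\circ$ by removing all points of $\ell_1$-distance less than $\frac12$ from an even vertex. The points at distance $\frac12$ from a given even vertex form a copy of $K$.

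For each face $F$ of $C$ having an odd vertex, the odd vertices of $F$ form a simplex of $\Sigma_1$, and $F\cap C^\circ$ is a convex polytope. These simplices cover $\Sigma_1$ and these polytopes cover $C^\circ$. In both cases, a family of them has non-empty intersection if and only if the faces have a common odd vertex, and then the intersection is contractible. By the Nerve Theorem, $\Sigma_1$ and $C^\circ$ are homotopy equivalent. As coefficients are in a field, it suffices to show that $H_3(Y)=0$ for the universal cover $Y$ of $C^\circ$.

Let $S$ range over the components of the preimages in $Y$ of the above copies of $K$. Attaching a cone to each $S$ restores the corners of the lifted cubes. The result is a simply connected cube complex $\hat C$ of dimension $4$. Its vertex links are $K$ and the coverings $S$ of $K$, which are flag. So $\hat C$ is CAT(0).

Projection onto a small ball around the apex of the cone over $S$ maps $Y$ into the boundary sphere of this ball, and maps $S$ homeomorphically onto it. Thus, $S$ is a retract of $Y$. It follows that $S$ is simply connected, that is, $S\cong\tilde K$. Since $\hat C$ and the cones are contractible, the Mayer--Vietoris sequence yields $H_3(Y)\cong\bigoplus_S H_3(S)=0$.
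\end{proof}

\subsection{Cochains}\label{coch}
Consider $k$ as a $2$-cochain on $\Sigma$, with value $k(u,u')$ on the triangle $\{v,v+u,v+u+u'\}$. This is the characteristic function of the triangles contained in a coset of $V_{t_0}$. Define a $3$-cochain $\kappa$ as $\delta k$ on the tetrahedra contained in a coset of $V_{\sigma_0}$, and as $0$ on all others.

If $\sigma\neq\sigma_0$ is maximal, then $\kappa$ vanishes on the cosets of $V_\sigma$. Indeed, such a coset meets a coset of $V_{\sigma_0}$ within a coset of $V_t$, $t$ a proper face of $\sigma_0$, and there $\delta k=0$ by Fact~\ref{ext}(i). Thus, putting $\vep_q=1$ if $|q|=\sigma_0$ and $\vep_q=0$ otherwise, we have $\kappa=\vep_q\delta k$ on each coset of $V_{|q|}$. In particular, $\kappa$ is a cocycle.

Let $\tilde\Sigma\to\Sigma$ be the covering which consists of two copies of the universal cover of each component. We denote cochains and their lifts alike. By Lemma~\ref{cover}, there is a $2$-cochain $c$ on $\tilde\Sigma$ with $\delta c=\kappa$. For $q\in Q$, the cosets of $V_{|q|}$ lift to pairwise disjoint simplices of $\tilde\Sigma$, on each of which $c+\vep_qk$ is a cocycle. Choose a $1$-cochain $\tau_q$ on the union of these simplices such that
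\begin{equation}\label{tau}
\delta\tau_q=c+\vep_qk.
\end{equation}

\subsection{The representation}\label{model}
For $v\in V$, let $G_v$ be the space of all $\F$-valued functions on the fibre of $\tilde\Sigma$ over $v$. We consider $\F$ as the subspace of constants; it is a proper subspace. Lifting an edge $\{v,v'\}$ of $\Sigma$ gives an isomorphism $G_v\cong G_{v'}$ which fixes the constants. Within a coset of any $V_\sigma$ these isomorphisms are compatible, and we use them as identifications. Put
\[ X=\{(v,f)\mid v\in V,\ f\in\Hom(\Omega,G_v)\}. \]
For $\omega\neq0$ and $u\in V(\F\omega)$, let $\tau(v,u,\omega)\in G_v$ be the function whose value at $\tilde v$ is the value of $\sum_{q\in\omega}\tau_q$ on the lift of $\{v,v+u\}$ at $\tilde v$; for $u=0$ it is $0$. For $x=(v,f)$ and $x'=(v+u,f')$ put
\[ D(x,x',\omega)=f(\omega)+f'(\omega)+\tau(v,u,\omega), \]
and $D(x,x',0)=0$. This is symmetric in $x,x'$, and linear in $\omega$ on any subspace $B$ with $u\in V(B)$.

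Let $x''=(v+u+u',f'')$ where $u,u'\in V(\F\omega)$. Add the equations \eqref{tau} for all $q\in\omega$. Since $\omega$ has even size, $c$ cancels and we get
\begin{equation}\label{D}
D(x,x'',\omega)=D(x,x',\omega)+D(x',x'',\omega)+k(u,u')\vep(\omega).
\end{equation}
(If two of the three vertices coincide, then this holds trivially, with $k(u,u')=0$.)

For $a=(U,N,h,B)$ in $L_K$, let $\rho(a)$ consist of the pairs $x=(v,f)$, $x'=(v+u,f')$ such that $u\in U$ and
\[ D(x,x',\omega)\in\F\ \text{ for }\omega\in B,\qquad D(x,x',\omega)=h(u,\omega)\ \text{ for }\omega\in N. \]
By \eqref{tw} and \eqref{D}, $\rho(a)$ is an equivalence relation. Clearly, $\rho$ preserves order. By Fact~\ref{ops} and linearity of $D$ in $\omega$, it preserves meets.

Given $x$ and $u\in U$, we can choose $f'$ so that $D(x,x',-)$ is any prescribed linear map on $B$. Hence $\rho(a)$ determines $U$. The pairs with $u=0$ are those where $f+f'$ maps $B$ into $\F$ and $N$ to $0$. They determine $B$ and $N$, because $0\neq\F\neq G_v$. Then $h$ is determined, too. So $\rho$ is injective.

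It remains to show $\rho(a+a')\subseteq\rho(a)\circ\rho(a')$. We use the notation of Fact~\ref{ops}. Let $x=(v,f)$ and $x''=(v+u'',f'')$ be related by $\rho(a+a')$. Write $u''=u+u'$ with $u\in U$ and $u'\in U'$, and define a linear form $r$ on $N\cap N'$ by
\[ r(\omega)=D(x,x'',\omega)+h(u,\omega)+h'(u',\omega)+k(u,u')\vep(\omega). \]
The last three terms are the second component of $(u,h(u))+(u',h'(u'))$, computed in $E(N\cap N')$. This has two consequences. First, $r$ vanishes on $N_0$, where $D(x,x'',\omega)=h_+(u'',\omega)$. Second, replacing $u,u'$ by $u+w,u'+w$ with $w\in U\cap U'$ adds $d(w,-)$ to $r$. The forms $d(w,-)$ are all the forms on $N\cap N'$ which vanish on $N_0$. Thus, we can choose $u,u'$ such that $r=0$.

We look for $x'=(v+u,f')$. Define linear maps into $G_{v+u}$ by
\begin{align*}
F(\omega)&=f(\omega)+\tau(v,u,\omega)&&\text{for }\omega\in B,\\
F'(\omega)&=f''(\omega)+\tau(v+u,u',\omega)&&\text{for }\omega\in B'.
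\end{align*}
Then $(x,x')\in\rho(a)$ and $(x',x'')\in\rho(a')$ hold if and only if
\begin{itemize}
\item modulo constants, $f'$ equals $F$ on $B$ and $F'$ on $B'$;
\item $f'$ equals $F+h(u)$ on $N$ and $F'+h'(u')$ on $N'$.
\end{itemize}
By \eqref{D}, for $\omega\in B\cap B'$ one has $F(\omega)+F'(\omega)=D(x,x'',\omega)+k(u,u')\vep(\omega)$, which is a constant. So the first two requirements agree on $B\cap B'$. The other two agree on $N\cap N'$, since $r=0$. Now write $G_{v+u}=\F\oplus G'$. The $G'$-component of $f'$ is prescribed, consistently, on $B$ and $B'$, and the $\F$-component on $N$ and $N'$. Both extend to linear maps on $\Omega$. This gives $x'$ and proves Theorem~\ref{pos}.\qed

\section{Obstructions to linearity}\label{obs}

\begin{theorem}\label{neg}
\begin{enumerate}
\item If $\pi_1(M)\to\pi_1(K)$ is trivial, then $L_K$ is not linear.
\item $\ov L_K$ is not linear.
\item The dual of $L_K$ is not linear.
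\end{enumerate}
\end{theorem}

\noindent
Parts (i), (ii), and (iii) are proved in Subsections~\ref{transport}, \ref{link}, and \ref{dual}, respectively.

\subsection{Summing over the manifold}
\begin{lemma}\label{sum}
Let $A$ be a vector space and, for each edge $e$ of $M$, let $\theta_e:N_e\to A$ be linear. For the triangles $t$ of $M$ put $\theta_t=\sum_{e\subseteq t}\theta_e|_{N_t}$. If $\theta_t=0$ for all $t\neq t_0$ and if $\theta_{t_0}$ vanishes on $N_{t_0}\cap\ker\vep$, then $\theta_{t_0}=0$.
\end{lemma}
\begin{proof}
Choose in $Q$ one copy of each tetrahedron of $M$. A triangle $t$ of $M$ lies in exactly two tetrahedra of $M$; let $\omega_t\in N_t$ consist of their chosen copies. A tetrahedron containing an edge $e$ has exactly two triangles containing $e$. Hence $\sum_{t\supseteq e}\omega_t=0$ and
\[ \theta_{t_0}(\omega_{t_0})=\sum_t\theta_t(\omega_t)=\sum_e\theta_e\Bigl(\sum_{t\supseteq e}\omega_t\Bigr)=0, \]
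all sums being taken within $M$. Since $\vep(\omega_{t_0})=1$, the claim follows.
\end{proof}

\subsection{The local system of a representation}\label{transport}
Consider a normalized representation $\rho$ of $L_K$ or $\ov L_K$ on $X$ with $\rho(\phi)\neq X^2$. Such exists if the lattice is linear. By Lemma~\ref{co}, the set of $\phi$-blocks is an affine space over $A\otimes V$, where $A\neq0$. Fix $0\neq s\in A$ and a $\phi$-block $F$, and put $F_p=F+s\otimes p$ for $p\in P$. Applying Lemma~\ref{co} to the sublattice of the $\phi_N$, each $F_p$ is an affine space over $A_p\otimes\Omega^*=\Hom(\Omega,A_p)$ for some $A_p$. The set $F_p/\phi_N$ of its $\phi_N$-blocks is an affine space over $\Hom(N,A_p)$.

Let $e=\{p,p'\}$ be an edge. The blocks $F_p$ and $F_{p'}$ lie in one block of $\psi_e=\beta_e+\phi$. By permutability, each point of $F_p$ is $\beta_e$-related to some point of $F_{p'}$, and conversely. By Fact~\ref{calc}(i), this induces a bijection
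\[ T_{pp'}:F_p/\phi_{N_e}\to F_{p'}/\phi_{N_e} \]
which is compatible with all $\phi_N$, $N\subseteq N_e$. Since $\dim N_e\geq2$, Lemma~\ref{co}(ii) shows that $T_{pp'}$ is affine, with linear part given by an isomorphism $g_{pp'}:A_p\to A_{p'}$. Also, $T_{p'p}=T_{pp'}^{-1}$.

By Fact~\ref{calc}(ii), for a triangle $t=\{p,p',p''\}$ and $N\subseteq N_t$ we have
\begin{equation}\label{flat}
T_{p''p}T_{p'p''}T_{pp'}=\id\ \text{ on }F_p/\phi_N,\quad\text{if }t\neq t_0\text{ or }\vep|_N=0.
\end{equation}
For any $t$, this applies to $N=N_\sigma$ where $\sigma\supseteq t$ is maximal. Thus, the $g_{pp'}$ form a local system on $K$.

\begin{lemma}\label{nonconst}
This local system is not constant on $M$.
\end{lemma}
\begin{proof}
Otherwise, identify the $A_p$, $p\in M$, accordingly, and choose an origin in each $F_p$. For an edge $e=\{p,p'\}$ of $M$, both $T_{pp'}$ and $T_{p'p}$ then become the translation by some $\theta_e\in\Hom(N_e,A_p)$. By \eqref{flat}, Lemma~\ref{sum} applies. Hence the equation in \eqref{flat} holds also for $t=t_0=\{p,p',p''\}$ and $N=N_{t_0}$.

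Put $e_0=\{p,p'\}$ and choose $\beta_{e_0}$-related points $x\in F_p$ and $x'\in F_{p'}$. Moving from $x$ along the other two edges $e_1,e_2$ leads to a point which is $\phi_N$-related to $x'$. By Fact~\ref{calc}(iii), $x$ and $x'$ are related by $\beta_{e_1}+\beta_{e_2}$, and so by $\phi$. This contradicts $F_p\neq F_{p'}$.
\end{proof}

Part (i) of Theorem~\ref{neg} follows.

\subsection{The lattice $\ov L_K$}\label{link}
Continue with a representation of $\ov L_K$ as above. We show that the local system is constant on $M$, contradicting Lemma~\ref{nonconst}. Now, $A$ is the group of $[\phi,1]$ at any point, and $A_p$ is the group of $[0,\phi]$ at the points of $F_p$.

Let $\sigma$ be a triangle or tetrahedron of $M$. The interval $R(\sigma,N_\sigma)$ shares $[\phi,\psi_\sigma]$ with $[\phi,1]$, and it shares $[\phi_{N_\sigma},\phi]$ with $[0,\phi]$. Both subintervals have height at least $2$. Thus, the group of $R(\sigma,N_\sigma)$ at the points of $F_p$ is identified with both $A$ and $A_p$. This yields an isomorphism $\lambda_{\sigma,p}:A\to A_p$, for any $p\in P$, whether or not $p\in\sigma$.

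If $t$ is a triangle of the tetrahedron $\sigma$, then $R(t,N_\sigma)$ is a subinterval of both $R(t,N_t)$ and $R(\sigma,N_\sigma)$. It contains $[\phi,\psi_t]$ and $[\phi_{N_\sigma},\phi]$, which have height $2$. Hence $\lambda_{t,p}=\lambda_{\sigma,p}$. Any two tetrahedra of $M$ are connected by a chain in which neighbours share a triangle. So $\lambda_p=\lambda_{\sigma,p}$ does not depend on $\sigma$.

Finally, consider an edge $e=\{p,p'\}$ of $M$ and a triangle $t\supseteq e$ of $M$. The blocks $F_p$ and $F_{p'}$ lie in one $\psi_t$-block. Modulo $\phi_{N_t}$, the latter is an affine space over $A\otimes E(t,N_t)$. Here, $\beta_e+\phi_{N_t}$ corresponds to the atom spanned by $(u_e,0)$. So $T_{pp'}$ induces the translation by $s\otimes(u_e,0)$. Translations have the identity as linear part, whence $g_{pp'}\lambda_p=\lambda_{p'}$. This proves part (ii) of Theorem~\ref{neg}.

\subsection{The duals}\label{dual}
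In this subsection, $\vee$ and $\wedge$ denote join and meet in the dual lattices. In the dual of $\ov L_K$, the interval above $\phi$ consists of the $\phi_N$ and is isomorphic to $\lt(\Omega)$.

\begin{lemma}\label{d1}
Any normalized representation $\rho$ of the dual of $\ov L_K$ on $X$ has $\rho(\phi)=X^2$.
\end{lemma}
\begin{proof}
Otherwise, the set of $\phi$-blocks is an affine space over $A\otimes\Omega$ with $A\neq0$. Fix $0\neq s\in A$, and choose points $x_q$, $q\in Q$, such that the $\phi$-blocks of $x_q$ and $x_{q'}$ differ by $s\otimes\{q,q'\}$ for $q\neq q'$.

Let $\sigma$ be an edge or triangle of $M$ and $E=E(\sigma,N_\sigma)$. The dual of $R(\sigma,N_\sigma)$ is isomorphic to $\lt(E^*)$, and $\dim E\geq3$. It shares the interval from $\phi$ to $\phi_{N_\sigma}$ with the above copy of $\lt(\Omega)$, so its group is identified with $A$. The points $x_q$ with $|q|\supseteq\sigma$ lie in one $\phi_{N_\sigma}$-block. Thus, any two of them have a difference
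\[ d_\sigma(q,q')\in A\otimes E^*=\Hom(E,A), \]
and $d_\sigma(q,q')(0,f)=f(\{q,q'\})\,s$ for $f\in N_\sigma^*$ and $q\neq q'$.

For an edge $e$ we have $d_e(q,q')+d_e(q',q'')=d_e(q,q'')$. Hence there is a linear map $\theta_e:N_e\to A$ with
\[ \theta_e(\{q,q'\})=d_e(q,q')(u_e,0). \]
Let $t\supseteq e$ be a triangle and $\{q,q'\}\in N_t$. The interval $R(e,N_t)$ is contained in both $R(e,N_e)$ and $R(t,N_t)$, and it contains $\phi$ and $\phi_{N_t}$. Computing the difference of $x_q$ and $x_{q'}$ in this common subinterval, we get $\theta_e(\{q,q'\})=d_t(q,q')(u_e,0)$.

In $E(t,N_t)$, the three vectors $(u_e,0)$, $e\subseteq t$, have sum $0$ if $t\neq t_0$, and sum $(0,\vep|_{N_t})$ if $t=t_0$. In the notation of Lemma~\ref{sum}, it follows that $\theta_t=0$ for $t\neq t_0$, and that $\theta_{t_0}(\omega)=\vep(\omega)s$. This contradicts that lemma, since $\vep|_{N_{t_0}}\neq0$.
\end{proof}

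To prove part (iii) of Theorem~\ref{neg}, assume that the dual of $L_K$ is linear. We derive a representation which contradicts Lemma~\ref{d1}. In the dual of $L_K$, the elements above $\phi$ are the $\phi_{N,B}=(0,N,0,B)$, ordered by inclusion in both components. Choose a normalized representation $\rho$ on $X$ with $\rho(\phi_{0,\Omega})\neq X^2$. By Lemma~\ref{co}, the set $Y$ of $\phi$-blocks is an affine space over some $W\otimes\Omega$, and $\phi_{N,N}$ corresponds to $W\otimes N$.

We claim that there is a subspace $W_0$ of $W$ such that each $\phi_{N,B}$ is represented on $Y$ by the cosets of
\begin{equation}\label{layers}
W\otimes N+W_0\otimes B.
\end{equation}
For $0\neq\omega\in\Omega$ put $\mu_\omega=\phi_{0,\F\omega}$ and $\nu_\omega=\phi_{\F\omega,\F\omega}$. If $\omega'\neq0,\omega$, then
\[ (\mu_\omega\vee\nu_{\omega'})\wedge\nu_\omega=\mu_\omega,\qquad (\mu_\omega\vee\nu_{\omega+\omega'})\wedge\nu_{\omega'}=\mu_{\omega'}. \]
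By the first equation, $\rho(\mu_\omega)$ is invariant under the translations from $W\otimes\omega'$, and these generate all translations of $Y$. So $\mu_\omega$ corresponds to $W_\omega\otimes\omega$ for some subspace $W_\omega$. By the second equation, $W_\omega$ does not depend on $\omega$. The claim follows since $\phi_{N,B}$ is the join of $\phi_{N,N}$ and the $\mu_\omega$, $\omega\in B$.

Write $W=W_0\oplus W_1$. By the choice of $\rho$ we have $W_1\neq0$. Let $X_1$ be the union of the $\phi$-blocks in one coset of $W_1\otimes\Omega$, and let $\rho_1(a)$ be the restriction of $\rho(a)$ to $X_1$. Then $\rho_1$ preserves meets and $\rho_1(\phi)\neq X_1^2$.

Consider $a=(U,N,h,B)$ and $a_0=(U,N,h,N)$. In the dual order $a_0$ is below $a$, and $a\wedge\phi=a_0\wedge\phi$, $a\vee\phi=\phi_{N,B}$, $a_0\vee\phi=\phi_{N,N}$. If $(x,x')\in\rho_1(a)$, then by \eqref{layers} the $\phi$-blocks of $x$ and $x'$ differ by an element of $W_1\otimes N$. So $x$ and $x'$ are related by $a\wedge(a_0\vee\phi)$, which is $a_0$ by modularity. Thus, $\rho_1(a)$ depends only on the image of $a$ in $\ov L_K$.

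Finally, let $(x,x'')\in\rho_1(a\vee a')$ where $a'=(U',N',h',B')$. Choose $x'\in X$ with $(x,x')\in\rho(a)$ and $(x',x'')\in\rho(a')$. In $Y$, the differences $x'-x$ and $x'-x''$ have the same $W_0\otimes\Omega$-component $z$. By \eqref{layers}, $z\in W_0\otimes(B\cap B')$. The last component of $a\wedge a'$ is $B\cap B'$. So, by \eqref{layers} and permutability with $\phi$, there is a point which is $(a\wedge a')$-related to $x'$ and whose $\phi$-block differs from that of $x'$ by $z$. This point lies in $X_1$ and may replace $x'$. Hence $\rho_1(a\vee a')=\rho_1(a)\circ\rho_1(a')$.

Thus, $\rho_1$ induces a normalized representation of the dual of $\ov L_K$, contradicting Lemma~\ref{d1}. This completes the proof of Theorem~\ref{neg}.\qed

\section{Varieties, duality, and undecidability}\label{concl}

Observe that a non-zero $3$-cycle in a connected triangulated $3$-manifold has to contain all tetrahedra. So there is none if the manifold is not compact.

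\subsection{Proof of Theorem~\ref{main}}
Let $K=M$ be a flag triangulation of the $3$-torus, and put $L=L_K$. Then $\tilde K$ is $\mathbb{R}^3$, and $L$ is linear by Theorem~\ref{pos}. By Theorem~\ref{neg}, neither its homomorphic image $\ov L_K$ nor its dual is linear.\qed

\medskip
In particular, the finite lattice $\ov L_K$ satisfies every identity valid in all linear lattices, and is not linear. This is in contrast to the lattices of \cite{h91}, whose non-linearity is witnessed by identities.

\subsection{Proof of Theorem~\ref{undec}}
By the Novikov--Boone Theorem \cite[Chapter 12]{rot}, there is a finitely presented group $G$ with unsolvable word problem. Fix a finite connected $2$-dimensional complex $K_0$ whose fundamental group is the free product $G*\langle z\rangle$ with an infinite cyclic group. Given a word $w$ in the generators of $G$, put $w'=wzw^{-1}z^{-1}$. If $w=1$ in $G$, then $w'=1$. Otherwise, $w'$ has infinite order.

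Triangulate $M=S^1\times S^2$. Form the disjoint union of $K_0$ and $M$, and attach an annulus with one end along an edge path representing $w'$ and the other along an edge cycle generating $\pi_1(M)$. After subdivision one obtains a $3$-dimensional flag complex $K_w$, all tetrahedra of which lie in $M$. By van Kampen's Theorem, $\pi_1(K_w)=G*\langle z\rangle$, and the generator of $\pi_1(M)$ maps to $w'$. The complex $K_w$ and the finite modular lattice $L_{K_w}$ can be computed from $w$.

If $w=1$, then $L_{K_w}$ is not linear, by Theorem~\ref{neg}(i). If $w\neq1$, then each component of the preimage of $M$ in the universal cover of $K_w$ is $\mathbb{R}\times S^2$. So this cover has no non-zero $3$-cycle, and $L_{K_w}$ is linear by Theorem~\ref{pos}. Thus, an algorithm for linearity would solve the word problem of $G$.\qed

\subsection{Remaining questions}
The above does not tell whether the equational theory of linear lattices is decidable, nor whether it is self-dual. Also, the lattice of Theorem~\ref{main} has been represented on an infinite set. It is not a lattice of subspaces, since its dual would then be one, too. So our proof leaves open whether the lattices embeddable into subspace lattices over a given field form a variety.

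\end{document}
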